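\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{theorem}{Theorem}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\Hom{{\rm Hom}}

\begin{document}

\title{Higher order Fourier analysis with dimension-free quasipolynomial bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $k$ we prove an inverse theorem for the Gowers norm $U^{k+1}$ with quasipolynomial bounds that hold uniformly on all finite abelian groups of order coprime to $k!$. The correlating function is a nilsequence of degree $k$ and polylogarithmic dimension on a free abelian group that maps onto the given group. We deduce this from a quasipolynomial structure theorem for Freiman multi-homomorphisms, valid in any number of variables and on all finite abelian groups. The only deep input is Sanders's theorem in one variable. No equidistribution theory is used.
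\end{abstract}

\tableofcontents

\section{Introduction}

This paper develops higher order Fourier analysis with bounds that depend on neither the rank nor the exponent of the underlying group.

Let $f$ be a bounded function on a finite abelian group $A$. Szegedy \cite{Sz} asked how the function $f(x_1+\dots+x_k)$ can be regularized. He answered this on the ultra product by decomposing $f$ into higher order characters, and he showed that the characters of order $k$ account for the norm $U^{k+1}$. An answer of this kind carries no bounds. We study the effective question.

\medskip

{\it If $\|f\|_{U^{k+1}}\geq\delta$, then how complicated is the character responsible for this, and how strongly does it correlate with $f$?}

\medskip

The qualitative side is well understood. Inverse theorems were proved for $\mathbb{F}_p^n$ by Bergelson, Tao and Ziegler \cite{BTZ,TZ}, for cyclic groups by Green, Tao and Ziegler \cite{GTZ}, and for all groups, in terms of nilspaces, by Szegedy \cite{Sz2} and by Candela and Szegedy \cite{CS}. Candela, Gonz\'alez-S\'anchez and Szegedy replaced nilspaces by nilsequences, first on an extension of the group \cite{CGS1} and then on the group itself \cite{CGS2}, as conjectured by Jamneshan and Tao \cite{JT}.

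Beyond the $U^3$ norm \cite{GT,San,JT} the quantitative theory has two separate branches. For cyclic groups bounds were found by Manners \cite{Man} and made quasipolynomial by Leng, Sah and Sawhney \cite{LSS}. For $\mathbb{F}_p^n$ with a fixed prime $p>k$ they were found by Gowers and Mili\'cevi\'c \cite{GM} and made quasipolynomial by Mili\'cevi\'c \cite{M2}, and Green and Peluse \cite{GP} obtained polynomial bounds for $U^4$. Neither branch covers $(\Z/N\Z)^n$ uniformly in $N$ and $n$. For general groups the strongest result is due to Mili\'cevi\'c \cite{M1}. He proved a quasipolynomial structure theorem for Freiman bihomomorphisms, and from it an inverse theorem for $U^4$ on groups of order coprime to $6$. We know of no bounds in the literature for $U^5$ or any higher norm on general groups.

We obtain quasipolynomial bounds for norms of every order. One argument treats cyclic groups, vector spaces and the groups in between.

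\subsection{Explanation of the results}

Write $e(t)=e^{2\pi it}$, let $\{t\}\in(-1/2,1/2]$ be the signed fractional part, and put $\omega(t)=\max(0,1-10|t|)$. A {\bf bracket phase} of {\bf degree} $k$ and {\bf size} $m$ on $\Z^n$ is a function
\begin{equation}\label{phase}
\chi(x)=e\bigl(P(x,t_1,\dots,t_m)\bigr)\prod_{j=1}^m\omega(t_j),\qquad t_j=\{P_j(x,t_1,\dots,t_{j-1})\}.
\end{equation}
Here the coordinates of $x$ have weight $1$, the variable $t_j$ has an integer weight $1\leq w_j<k$, and $P_j$ and $P$ are rational polynomials of weighted degree at most $w_j$ and $k$. These functions are our higher order characters. They are periodic nilsequences of degree $k$ and dimension at most $(m+1)^k$.

The {\bf main theorem} (Theorem \ref{inverse}) says the following. Let $|A|$ be coprime to $k!$ and let $\pi:\Z^n\to A$ be any surjective homomorphism. If $|f|\leq1$ and $\|f\|_{U^{k+1}}\geq\delta$, then some bracket phase $\chi$ of degree $k$ and size at most $L^C$ satisfies
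$$\bigl|\E_{x\in\Z^n}f(\pi x)\overline{\chi(x)}\bigr|\geq\exp(-L^C),\qquad L=2+\log(1/\delta).$$
The constant $C$ depends only on $k$. The converse holds with bounds of the same shape (Lemma \ref{converse}), so this characterizes the functions of large norm. In the language of \cite{CGS1}, the function $f$ correlates with a {\bf projected nilsequence}.

For an arbitrary finite abelian group the same statement holds with $\log|A/k!A|$ added to $L$. For cyclic groups this term is bounded. Taking $n=1$ and passing to an interval of length $|A|$ therefore gives a new proof of the theorem of \cite{LSS}.

Two further results hold for {\bf all finite abelian groups} with no extra term. Theorem \ref{structure} says that a map which is a Freiman homomorphism in each of $k$ variables agrees, on a set of quasipolynomial density, with a multi-affine bracket polynomial of polylogarithmic size. Theorem \ref{regular} says that if $\|f\|_{U^{k+1}}\geq\delta$ then $f(x_1+\dots+x_k)$ correlates with the phase of such a polynomial, up to functions of fewer variables. This is an effective version of the top layer of the regularization asked for in \cite{Sz}.

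Two things are not proved here. First, our nilsequence lives on an extension of $A$, whereas the obstructions in \cite{CGS2,M1,M2} live on $A$. Second, we do not remove the term $\log|A/k!A|$ from the main theorem. It enters only at the end, when a symmetric form is divided by $k!$.

\subsection{Remarks on the method}

The reduction of the inverse problem to Freiman multi-homomorphisms goes back to Gowers \cite{Gow} and to \cite{GM}. A related reduction is used in \cite{Man}. The inductions in \cite{GTZ,LSS,M2} produce a family of objects of high degree, indexed by one variable, and then show that the family is linear. This requires an equidistribution theory for the objects.

We go the other way. We analyze only the last variable $y$ and treat all other variables as a parameter $x$. Sanders's theorem gives
$$\phi(x,y)=c(x)+M(x)y+W(x)\{U(x)y\}$$
with matrices $M,W,U$. We show that these matrices can be chosen to be multi-homomorphisms in $x$, so that the induction hypothesis applies to them. Since they are only matrices, this is a problem in linear algebra over $\Z$.

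The treatment of $W$ and $U$ is a relative of the sunflower and linearization arguments of \cite{GTZ4}. The treatment of $M$ is a version, with parameters and arbitrary torsion, of the approximate cohomology problem of Kazhdan and Ziegler \cite{KZ}. Passing to subgroups that depend on the index, on which the linear relations become exact, is an idea of Mili\'cevi\'c (see \cite{M1,M2}). Green and Peluse \cite{GP} also use configurations of triples to construct corrections of low rank, over $\mathbb{F}_p$ and in one variable. The symmetry argument in Section 3 is that of Green and Tao \cite{GT}. The passage from bracket polynomials to nilmanifolds is in the spirit of Bergelson and Leibman \cite{BL}.

\section{Working with multi-affine maps}

\subsection{Basics and notation}

We write $F=\Z^n$ and $\T=\Q/\Z$. All subsets of $F^r$, and all functions with values in $\C$ or in a torsion group, are assumed to be periodic. Densities and averages are thus those of a finite quotient. Rational valued functions are assumed to be periodic modulo every integer, a property that is closed under sums and products. When we make a choice for each point, we make the same choice throughout each residue class. No bound will depend on the periods, on $n$, or on the dimension $N$ of a target $\T^N$.

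Fix $k$ and a parameter $L\geq2$. We say {\bf few} for at most $L^{O(1)}$, {\bf moderate} for at most $\exp(L^{O(1)})$ in absolute value, and {\bf large} for at least $\exp(-L^{O(1)})$. A set is {\bf dense} if its density is large. The implied constants in a conclusion depend only on $k$ and on those in the hypotheses. A rational vector or matrix is moderate if it has few entries and their numerators and denominators are moderate. A subspace is moderate if it is spanned by moderate vectors. By Cramer's rule, intersections, projections and orthogonal complements of moderate subspaces are moderate, and so are inverses of moderate matrices.

A {\bf $j$-line} in $F^r$ is obtained by fixing all variables except $x_j$. A {\bf $j$-quadruple} consists of points $x^1,x^2,x^3,x^4$ on a $j$-line with $x^1_j+x^4_j=x^2_j+x^3_j$. The line and any three of the $x^i_j$ are free coordinates on the set of quadruples. A map $\phi$ {\bf respects} the quadruple if its alternating sum $\phi(x^1)-\phi(x^2)-\phi(x^3)+\phi(x^4)$ vanishes. It is {\bf $j$-affine} if it respects all $j$-quadruples in its domain, and {\bf multi-affine} if this holds for every $j$. Multi-affine maps are the Freiman multi-homomorphisms of \cite{GM}.

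We use three principles, often without comment.

\begin{itemize}
\item {\it Pigeonholing.} An object with moderately many possible values is constant on a dense subset. This applies to moderate subspaces, to subgroups of an abelian group of moderate order, and to homomorphisms between such groups, since they have few generators.
\item {\it Popularity.} If $\Omega\subseteq F^r\times F^s$ is dense, then a dense set of points of $F^r$ have dense fibres. Every dense subset of these points has a dense preimage in $\Omega$. Whenever we shrink the domain of a function of some of the variables, we first restrict it to such points, so that $\Omega$ stays dense.
\item {\it Doubling.} By the Cauchy--Schwarz inequality, the set of $(x,y,y')$ with $(x,y),(x,y')\in\Omega$ is dense. In particular a dense set contains a dense set of $j$-quadruples.
\end{itemize}

Let $J\subseteq[r]$ and $z\in F^J$. For $I\subseteq J$ let $x(I)$ be obtained from $x$ by replacing $x_j$ with $z_j$ for all $j\in J\setminus I$. If $X\subseteq F^r$ is dense, then repeated doubling gives a {\bf base point} $z$ such that, for a dense set of $x$, all the points $x(I)$ lie in $X$. For these $x$ and any function $g$ on $X$ we have
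\begin{equation}\label{expand}
g=\sum_{I\subseteq J}g_I,\qquad g_I(x)=\sum_{I'\subseteq I}(-1)^{|I\setminus I'|}g(x(I')).
\end{equation}
The function $g_I$ does not depend on $x_j$ for $j\in J\setminus I$. For $j\in I$ it is a signed sum of differences of $g$ along $j$-lines.

We quote two results. The first combines the Balog--Szemer\'edi--Gowers theorem and Pl\"unnecke's inequality \cite{TV} with Sanders's theorem \cite[Theorem 1.1]{San}.

\begin{lemma}[Sanders]\label{sanders} Let $\Gamma$ be a finite subset of an abelian group with at least $e^{-L}|\Gamma|^3$ additive quadruples. Then there are a moderate integer $K$ and a set $\Gamma'\subseteq\Gamma$ with $|3\Gamma'-2\Gamma'|\leq K|\Gamma'|$, such that $2\Gamma'-2\Gamma'$ contains a proper coset progression
$$\Pi=H+\{n_1g_1+\dots+n_dg_d~:~|n_i|\leq N_i\}$$
with few generators and $|\Pi|\geq|\Gamma|/K$.
\end{lemma}

\begin{lemma}[Mahler, see {\cite[Chapter VIII]{Cas}}]\label{mahler} If all non-zero vectors of a lattice in a $d$-dimensional normed space have norm at least $\epsilon$, then the dual lattice contains $d$ independent vectors of dual norm at most $(d!)^2/\epsilon$.
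\end{lemma}

\subsection{Bracket forms}

\begin{definition} Give the coordinates of $x_i$ the {\bf support} $\{i\}$. A system of {\bf brackets} on $F^k$ is a list of functions $t_1,\dots,t_m$ with non-empty supports $I_1,\dots,I_m\subseteq[k]$, of the following kind. An {\bf $I$-polynomial} is a rational linear combination of products of coordinates and brackets, where in each product the supports are pairwise disjoint and contained in $I$. We require that $t_j=\{P_j\}$ for an $I_j$-polynomial $P_j$ in the coordinates and $t_1,\dots,t_{j-1}$. A {\bf form} of size $m$ is a vector of $[k]$-polynomials in one such system.
\end{definition}

Empty products are allowed. An example on $\Z^3$ is $\{\{\alpha x_1\}\beta x_2\}\gamma x_3+\theta x_1$. Sums and rational multiples of forms are forms, and so is the result of fixing some of the variables. All forms below have few brackets.

\begin{lemma}\label{cell} Given a form of size $m$, there is a partition of $F^k$ into at most $3^m$ {\bf cells} on each of which it is multi-affine as a rational valued function.
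\end{lemma}

\begin{proof} Confine each bracket to an interval of length $1/3$. If $t_1,\dots,t_{j-1}$ are multi-affine on a cell, then so is $P_j$, because in each product at most one factor depends on a given variable. An alternating sum of $t_j$ is then an integer of absolute value less than $1$, so it vanishes.
\end{proof}

The main result of this section is the converse.

\begin{theorem}[Structure of multi-affine maps]\label{structure} For every $k$ there is a constant $C$ with the following property. Let $L\geq2$, let $\Omega\subseteq F^k$ have density at least $e^{-L}$, and let $\phi:\Omega\to\T^N$ be multi-affine. Then there is a form of size at most $L^C$ that agrees with $\phi$ modulo $1$ on a subset of $\Omega$ of density at least $\exp(-L^C)$ in $F^k$.
\end{theorem}

Every finite abelian group is a quotient of some $F$ and a subgroup of some $\T^N$. So the theorem applies to Freiman multi-homomorphisms between arbitrary finite abelian groups.

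\subsection{One variable}

Fractional parts of vectors are taken coordinatewise.

\begin{lemma}[Approximate homomorphisms]\label{one} Let $S\subseteq F$ and let $\phi:S\to\T^N$ respect a dense set of quadruples. Then on a dense subset of $S$ we have
$$\phi(y)=c+My+W\{Uy\},$$
where $c\in\T^N$, $M\in\Hom(F,\T^N)$, $W\in\Q^{N\times d}$, $U\in\Q^{d\times n}$ and $d\leq L^{O(1)}$.
\end{lemma}

\begin{proof} Let $G$ be a finite quotient of $F$ on which $\phi$ is defined, and apply Lemma \ref{sanders} to the graph of $\phi$ in $G\times\T^N$. We may assume that all $N_i\geq1$. At most $K$ elements of $\Pi$ have first coordinate $0$, since the translates of $\Gamma'$ by them are disjoint. As $|\Gamma'+\Pi|\leq K|\Gamma'|$, some translate of $\Pi$ contains at least $|\Pi|/K$ points of $\Gamma'$. Translating $y$ changes each bracket by a function with at most three values. So we may translate $\phi$ and assume that the translate is $\Pi$ itself.

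Let $(\iota,\kappa):H\times\Z^d\to G\times\T^N$ be the homomorphism that parametrizes $\Pi$. Let $\Lambda\leq\Z^d$ be the projection of $\ker\iota$, which has full rank, and put $\|v\|=\max|v_i|/N_i$. A non-zero $v\in\Lambda$ has $\|v\|>1/K$. Otherwise $0,v,\dots,Kv$ would give $K+1$ elements of $\Pi$ with first coordinate $0$. By Lemma \ref{mahler} there are independent linear forms $\ell_1,\dots,\ell_d$ that are integral on $\Lambda$ and have moderate absolute value on the unit ball. We regard them as forms on $H\times\Z^d$.

The preimage $F'\leq F$ of the image of $\iota$ is free of finite index. Lift $F'\to G$ to a homomorphism $\sigma:F'\to H\times\Z^d$, and extend $\ell_i\sigma$ to a rational linear form $u_i$ on $F$. For a dense set of $y$ there is a point $p(y)\in H\times\Z^d$ over the unit ball with $\iota p(y)=y$ and $\kappa p(y)=\phi(y)$. Then $\nu(y)=p(y)-\sigma(y)$ lies in $\ker\iota$. Hence $\ell_i\nu(y)=\ell_ip(y)-u_iy$ is an integer, and it differs from $\{u_iy\}-u_iy$ by a moderate integer.

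The group $\ker\iota$ is the direct sum of $H\cap\ker\iota$, which has order at most $K$, and a copy of $\Lambda$. On the second summand $\kappa=\sum_i\ell_i(\cdot)w_i$ for some $w_i\in\Q^N$. Thus $\phi(y)=\kappa\sigma(y)+\kappa\nu(y)$ differs from
$$\kappa\sigma(y)+\sum_i(\{u_iy\}-u_iy)w_i$$
by a function with moderately many values. Extend $\kappa\sigma$ to $F$, using that $\T^N$ is divisible, and pigeonhole.
\end{proof}

This proves Theorem \ref{structure} for $k=1$, and the case $k=0$ is trivial. When a direction $j$ is fixed we write points of $F^r$ as $(p,a)$, where $a=x_j$.

\begin{corollary}\label{affine} Let $\phi$ be a $\T^N$-valued function on a subset of $F^r$. Suppose that $\phi$ respects a dense set of $j$-quadruples, or that $\phi(p,a)=\phi'(p,b)+\phi''(p,a+b)$ for some functions $\phi',\phi''$ and a dense set of $(p,a,b)$. Then $\phi$ is $j$-affine on a dense set.
\end{corollary}

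\begin{proof} The second hypothesis implies the first, by doubling $b$ and $a+b$. Now apply Lemmas \ref{one} and \ref{cell} on each popular line.
\end{proof}

For a rational vector or matrix we write $w\approx0$ if its entries have a moderate common denominator.

\begin{lemma}[Relations between brackets]\label{relation} Let $M,W,U$ be as in Lemma \ref{one}, and suppose that $My+W\{Uy\}$ is constant modulo $1$ on a dense set. Then there is a moderate subspace $V\leq\Q^d$ such that $Wv\approx0$ for all moderate $v\in V$, and $\xi U\approx0$ for all moderate $\xi\in V^\perp$.
\end{lemma}

\begin{proof} Let the dense set be $S$, with density $\alpha$, and put $K=\lceil4^d/\alpha\rceil$. Consider the group and the homomorphism
$$\Lambda=\{(y,t)\in F\times\Q^d~:~t-Uy\in\Z^d\},\qquad\theta(y,t)=My+Wt\in\T^N.$$
The map $\theta$ is constant on $\tilde S=\{(y,\{Uy\}):y\in S\}$. Translates of $\tilde S$ by elements with different values of $\theta$ are therefore disjoint. If these elements have Euclidean length $|t|\leq1$, then the translates lie in $F\times[-3/2,3/2]^d$, where $\Lambda$ has at most $4^d$ points over each $y$. So $\theta$ takes at most $K$ values on the elements with $|t|\leq1$.

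Let $\Lambda'=UF+\Z^d$ and $\epsilon=1/(dK)$. Start with $V=0$. As long as the orthogonal projection of $\Lambda'$ to $V^\perp$ has a non-zero vector of length at most $\epsilon$, adjoin to $V$ an element of $\Lambda'$ that projects to a shortest one. The adjoined vectors form a basis of $\Lambda'\cap V$. After subtracting integer combinations of the earlier ones, they have length at most $d\epsilon$.

Hence $\Lambda_V=\{(y,t)\in\Lambda:t\in V\}$ is generated by its elements with $|t|\leq1/K$. Their image $B$ under $\theta$ is symmetric and contains $0$. The sumsets $\{0\}\subseteq B\subseteq2B\subseteq\dots\subseteq KB$ have at most $K$ elements, so two consecutive ones coincide. Thus $\theta(\Lambda_V)$ is a group of order $q\leq K$. For $v\in V\cap\Z^d$ we have $(0,v)\in\Lambda_V$, so $qWv$ is integral.

The projection of $\Lambda'$ to $V^\perp$ has no non-zero vector of length at most $\epsilon$. By Lemma \ref{mahler}, $V^\perp$ is spanned by vectors $\xi$ of moderate length that are integral on $\Lambda'$. This says that $\xi$ and $\xi U$ are integral. The claims for all moderate vectors follow by Cramer's rule.
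\end{proof}

\subsection{Removing the brackets in the last variable}

For the rest of this section $k=r+1\geq2$, and we assume Theorem \ref{structure} for at most $r$ variables. We call $\Omega\subseteq F^r\times F$ {\bf dense over $X$} if $X$ is its projection to $F^r$, the set $X$ is dense, and every fibre $\Omega_x$ with $x\in X$ is dense.

A $\T^N$-valued function of $y$ is {\bf tame} if it is the sum of a homomorphism and a function with moderately many values. A sum of few tame functions is tame. Write $[W,U]$ for the function $W\{Uy\}$ modulo $1$, where $W$ has few columns. Modulo tame functions the following rules hold.
\begin{itemize}
\item $[W,U]$ is additive in $W$ and in $U$.
\item $[WB,U]=[W,BU]$ for every moderate matrix $B$.
\item $[W,U]=0$ if $U\approx0$ or $W\approx0$.
\end{itemize}
Indeed, the vectors $\{Uy\}+\{U'y\}-\{(U+U')y\}$ and $B\{Uy\}-\{BUy\}$ have moderate size and moderate denominators, so they take moderately many values. The same holds for $\{Uy\}$ if $U\approx0$. If $W\approx0$, then $W(Uy-\{Uy\})$ takes moderately many values modulo $1$.

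\begin{lemma}\label{removal} Let $\phi$ be a $\T^N$-valued multi-affine map on a dense subset of $F^r\times F$. Then there is a form $\Psi$ such that on a dense subset
$$\phi(x,y)-\Psi(x,y)=c(x)+M(x)y,$$
where $c(x)\in\T^N$ and $M(x)\in\Hom(F,\T^N)$.
\end{lemma}

\begin{proof} Apply Lemma \ref{one} to each popular fibre. We get a set $\Omega$, dense over some $X$, and matrices $W(x),U(x)$ of a common shape such that
\begin{equation}\label{tame}
\phi(x,\cdot)-[W(x),U(x)]\quad\mbox{is tame on }\Omega_x\mbox{ for every }x\in X.
\end{equation}
For $j=1,\dots,r$ in turn we shrink $X$ and change $W,U$, keeping (\ref{tame}), so as to arrange the following.
\begin{itemize}
\item[($a_j$)] For a moderate $q$, the maps $qW$ and $qU$ are $j$-affine modulo $1$ on $X$.
\item[($b_j$)] The function $[W(x)-W(x'),U(z)-U(z')]$ is tame whenever $x,x'\in X$ lie on a $j$-line and $z,z'\in X$ lie on a $j$-line.
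\end{itemize}

For a dense set of $j$-quadruples in $X$, the four fibres have a dense intersection. On it the alternating sum of $\phi$ vanishes. After pigeonholing the tame parts, Lemma \ref{relation} applies to the $4d$ brackets belonging to $x^1,\dots,x^4$. It gives a moderate subspace $V\leq(\Q^d)^4$, which we may assume is the same for all these quadruples. So, for moderate vectors,
\begin{equation}\label{rels}
\sum_{i=1}^4\pm W(x^i)v^i\approx0\quad(v\in V),\qquad\sum_{i=1}^4\xi^iU(x^i)\approx0\quad(\xi\in V^\perp).
\end{equation}
For $s=1,2,4$ put $V_s=\{v^1:v\in V,\ v^i=0\mbox{ for }i>s\}$. Then $V_1\leq V_2\leq V_4\leq\Q^d$, and by duality
$$V_s^\perp=\{\xi^1~:~\xi\in V^\perp,\ \xi^i=0\mbox{ for }1<i\leq s\}.$$
Choose a moderate basis $v_1,\dots,v_d$ adapted to this flag, with dual basis $\xi_1,\dots,\xi_d$. Put $w_l=Wv_l$ and $u_l=\xi_lU$, so that $[W,U]=\sum_l[w_l,u_l]$ modulo tame functions. For each $l$ and $s$, either $v_l\in V_s$ or $\xi_l\in V_s^\perp$. Fix moderate vectors in $V$ or $V^\perp$ that witness these memberships. We may assume that one moderate $q$ clears the denominators in the corresponding relations (\ref{rels}). Restrict $X$ to popular values of $x^1$. The relations now say the following.

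\begin{enumerate}
\item If $v_l\in V_1$ then $w_l\approx0$ on $X$. If $v_l\notin V_4$ then $u_l\approx0$ on $X$. We delete these terms.
\item If $v_l\in V_2$ then $qw_l(x^1)$ modulo $1$ is a function of $x^2$. Otherwise $qu_l(x^1)$ modulo $1$ is a function of $x^3,x^4$. Fix $x^2_j$, and in a second round fix $x^3_j,x^4_j$. We get a dense subset of $X$ on which each of these functions is constant along $j$-lines. This gives ($b_j$).
\item The remaining terms have $v_l\in V_4$ and $\xi_l\in V_1^\perp$. So modulo $1$ both $qw_l(x^1)$ and $qu_l(x^1)$ are sums of a function of $x^2$, a function of $x^3$ and a function of $x^4$. Fix $x^3_j$ and apply Corollary \ref{affine} to the vector of all of them. This gives ($a_j$).
\end{enumerate}
A moderate change of basis preserves the properties obtained for earlier directions, and so does the deletion in the first item.

At the end $qW$ and $qU$ are multi-affine modulo $1$ for a moderate $q$. By the induction hypothesis they agree modulo $1$ with forms on a dense subset of $X$. Replace $W$ and $U$ by these forms divided by $q$. This changes them by functions that are $\approx0$, so (\ref{tame}) and ($b_j$) still hold. Choose a base point for $J=[r]$ and expand $W$ and $U$ as in (\ref{expand}). If $j\in I\cap I'$, then $[W_I(x),U_{I'}(x)]$ is tame by ($b_j$). The other terms add up to
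$$\Psi(x,y)=\sum_{I\cap I'=\emptyset}W_I(x)\{U_{I'}(x)y\}.$$
This is a form, in which the new brackets have supports $I'\cup\{k\}$. For a dense set of $x$ the function $\phi(x,\cdot)-\Psi(x,\cdot)$ is tame on $\Omega_x$. Pigeonholing in each fibre completes the proof.
\end{proof}

\subsection{Controlled triangles}

It remains to deal with $M(x)$. A homomorphism $F\to\T^N$ is {\bf small} if its image has moderate order. We will see that $M$ has many small alternating sums. We will make them vanish one direction at a time, without spoiling the directions already treated.

Fix $J\subseteq[r]$ and a direction $j\notin J$. A function is {\bf admissible} if it is $i$-affine for all $i\in J$ and one of the following holds: its values are killed by a moderate integer, or they are rational with a moderate common denominator. A {\bf product} is a function $WU$ modulo $1$, where $W$ and $U$ are admissible rational matrices of shapes $N\times m$ and $m\times n$ with $m\leq L^{O(1)}$. The values of a product are small, and a sum of two products is a product. A {\bf control} is an admissible function with values in $\Hom(F,Y)$ for an abelian group $Y$ of moderate order.

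\begin{lemma}[Lifting]\label{lift} After passing to a dense subset of a dense domain, the following hold.
\begin{enumerate}
\item An admissible $\T^N$-valued function lifts to an admissible rational function.
\item A control with $Y=\bigoplus_{l\leq m}\Z/d_l\Z$ lifts to an admissible integer matrix $U:F\to\Z^m$.
\item Let $u$ be a control, let $Y'\leq Y$, and let $\alpha$ be admissible with values in $\Hom(Y',\T^N)$. Then there is a product $R$ with $Ry=\alpha(uy)$ whenever $uy\in Y'$.
\end{enumerate}
\end{lemma}

\begin{proof} For the first part, apply Theorem \ref{structure} and Lemma \ref{cell} in the variables $J$, for each popular value of the other variables. For the second, divide the $l$-th coordinate by $d_l$, lift, and multiply by $d_l$.

For the third part take $U$ as in the second, with $m\leq\log_2|Y|$. Let the columns of $B$ be a basis of the preimage of $Y'$ in $\Z^m$. Then $\det B$ is moderate, so $B^{-1}U$ is admissible. Let $W$ be an admissible lift of the values of $\alpha$ on the columns of $B$, and put $R=WB^{-1}U$. If $uy\in Y'$ then $B^{-1}Uy$ is integral, and so $Ry=\alpha(uy)$.
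\end{proof}

A {\bf triangle} is a tuple $\tau=(p,a,b,c)$ with $a+b+c=0$. Its vertices are the points $(p,a),(p,b),(p,c)$ of $F^r$. We omit $p$ from the notation. Whenever we fix a variable below, its value is independent of $p$. So functions such as $a\mapsto u(z-a)$ or $u(z)$, with $z$ fixed, are admissible if $u$ is.

\begin{definition} A {\bf system} is a dense set of triangles together with a function
$$D(\tau)=M_1(a)+M_2(b)+M_3(c)\in\Hom(F,\T^N),$$
where each $M_i$ is the sum of an admissible function and a product. It is {\bf controlled} by the controls $(u_1,u_2,u_3)$ if $D(\tau)$ vanishes on $\ker u_1(a)\cap\ker u_2(b)\cap\ker u_3(c)$ for each of its triangles. A {\bf reduction} passes to a dense subset of the triangles and subtracts a product from each $M_i$.
\end{definition}

A product $WU$ need not be admissible. However, given few vectors $y_l$, we can fix each $Uy_l$ modulo the denominator of $W$. This cuts the domain of $M_i$ into moderately many {\bf parts}, on each of which all the functions $M_iy_l$ are admissible.

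\begin{lemma}[Elimination]\label{elim} A system controlled by $(u_1,u_2,u_3)$ has a reduction controlled by some $(u_1',0,u_3')$. If $u_3=0$ then $u_3'=0$.
\end{lemma}

\begin{proof} A configuration $(p,b_0,b_1,c_0,c_1,s)$ determines eight triangles
$$\tau_{ii'}=(a_{ii'},b_i,c_{i'}),\qquad\tau'_{ii'}=(a_{ii'},b_i+s,c_{i'}-s),$$
where $i,i'\in\{0,1\}$ and $a_{ii'}=-b_i-c_{i'}$. By three doublings, all eight belong to the system for a dense set of configurations. We have
$$\sum_{i,i'}(-1)^{i+i'}\bigl(D(\tau_{ii'})-D(\tau'_{ii'})\bigr)=0,$$
since each vertex occurs twice with opposite signs. Let $K\leq F$ be the common kernel of all the maps
$$u_1(a_{ii'}),\qquad u_2(b_i+s),\qquad u_3(c_{i'}),\qquad u_3(c_{i'}-s).$$
Each $D(\tau'_{ii'})$ vanishes on $K$. Let $Y$ be the target of $u_2$ and put
$$Z=\{(u_2(b_0)y,u_2(b_1)y)~:~y\in K\}\leq Y\times Y.$$
Let $Y'$ be the first projection of $Z$, and let $Y''=\{\eta:(\eta,0)\in Z\}\leq Y'$.

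For a triangle $\tau$ of the system, the formula $\psi_\tau(u_2(b)y)=D(\tau)y$, where $y\in\ker u_1(a)\cap\ker u_3(c)$, defines a homomorphism $\psi_\tau$ on a subgroup of $Y$. Write $\psi_{ii'}$ for $\psi_{\tau_{ii'}}$. The identity above gives
\begin{equation}\label{split}
\psi_{00}\eta=\psi_{01}\eta+(\psi_{10}-\psi_{11})\eta'\qquad\mbox{for all }(\eta,\eta')\in Z.
\end{equation}

We may assume that $Z$ is the same for all configurations. Fix few generators $(\eta_l,\eta_l')$ of $Z$. For each configuration, the tuples $(y_l)$ of vectors in $K$ that map to these generators form a coset of moderate index. So one tuple works for a dense set of configurations. We may further assume that each vertex lies in a fixed part for the vectors $y_l$. Call the remaining configurations good.

A configuration is determined by the triangle $\tau_{00}=(a,b,c)$ together with any one of the triples
\begin{center}
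(i) $b_1,\ c_1,\ s$;\qquad(ii) $b_1-b_0,\ c_1-c_0,\ b_0+s$;\qquad(iii) $b_1,\ c_1-c_0,\ c_0-s$.
\end{center}
Choose values for the three triples independently at random. For a popular $\tau_{00}$, all three resulting configurations are good with large probability. So we can fix the values in such a way that this holds for a dense set of triangles $\tau_{00}$. We restrict to that set and draw one conclusion from each configuration.

In (i), $\tau_{01}$ depends only on $b$, while $\tau_{10}$ and $\tau_{11}$ depend only on $c$. By (\ref{split}),
$$\psi_{00}=\alpha(b)+\beta(c)\quad\mbox{on }Y',$$
where $\alpha(b)$ is the restriction of $\psi_{01}$, and the homomorphism $\beta(c)$ vanishes on $Y''$. Both $\alpha$ and $\beta$ are admissible, because $\alpha(b)\eta_l=D(\tau_{01})y_l$ and $\beta(c)\eta_l=(D(\tau_{10})-D(\tau_{11}))y_l$.

In (ii), $b_i+s$ is fixed, and $a_{ii'}$ and $c_{i'}-s$ depend only on $a$. So $K=\ker v(a)\cap\ker u_3'(c)$, where $v$ is a control and $u_3'$ consists of $u_3$ and a translate of $u_3$. This subgroup is killed by $u_1(a)$ and $u_3(c)$, and $u_2(b)$ maps it into $Y'$.

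In (iii), every vertex other than $b_0$ depends only on $a$ or only on $c$. So $K\cap\ker u_2(b_1)=\ker v'(a)\cap\ker v''(c)$ for some controls $v',v''$, and $u_2(b)$ maps this subgroup into $Y''$. Hence there is a homomorphism $\kappa$ from a subgroup of the target of $v''$ to $Y/Y''$ such that
$$u_2(b)y+Y''=\kappa(v''(c)y)\qquad\mbox{for all }y\in\ker v'(a).$$
We may assume that $\kappa$ is the same for all triangles.

By Lemma \ref{lift} there are products $R_2(b)$ and $R_3(c)$ such that
$$R_2y=\alpha(u_2y)\ \mbox{ if }u_2y\in Y',\qquad R_3y=\beta\kappa(v''y)\ \mbox{ if }v''y\in\kappa^{-1}(Y'/Y'').$$
Put $u_1'=(v,v')$. If $y$ is killed by $u_1'(a)$ and $u_3'(c)$, then $\eta=u_2(b)y$ lies in $Y'$ and
$$D(\tau_{00})y=\psi_{00}\eta=\alpha(b)\eta+\beta(c)\eta=R_2(b)y+R_3(c)y.$$
So $D-R_2-R_3$ is controlled by $(u_1',0,u_3')$.
\end{proof}

\begin{lemma}\label{vanish} Every controlled system has a reduction with $D=0$.
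\end{lemma}

\begin{proof} The roles of the three vertices are symmetric. So after two applications of Lemma \ref{elim} we may assume that the system is controlled by $(u,0,0)$. Then $D(\tau)=\psi_\tau u(a)$ for a homomorphism $\psi_\tau$ on the image of $u(a)$.

Two triangles with the same $c$ can be written as $(a,a'+s,c)$ and $(a',a+s,c)$. Doubling $a$ and $a'$, we get a dense set of configurations $(p,a_0,a_1,a_0',a_1',s)$ for which the eight triangles
$$\tau_{ii'}=(a_i,a'_{i'}+s,c_{ii'}),\qquad\tau'_{ii'}=(a'_{i'},a_i+s,c_{ii'})$$
belong to the system. Again $\sum(-1)^{i+i'}(D(\tau_{ii'})-D(\tau'_{ii'}))=0$. Let $K$ be the common kernel of $u(a_1),u(a_0'),u(a_1')$. Six of the eight terms vanish on $K$, so $\psi_{\tau_{00}}=\psi_{\tau_{01}}$ on $Y'=u(a_0)K$.

As before, we fix $Y'$, vectors $y_l\in K$ that map to its generators, and the parts containing the vertices. Then we extend a dense set of triangles $\tau_{00}$ to such configurations in two ways, with fixed values of
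\begin{center}
(i) $a_1,\ a_1',\ s$;\qquad(ii) $a_1,\ a_0',\ a_1'$.
\end{center}
In (i), $\tau_{01}$ depends only on $a=a_0$. So $\psi_{\tau_{00}}=\alpha(a)$ on $Y'$, where $\alpha$ is admissible. In (ii), $K$ is the kernel of a control $u_0$ that depends only on $p$, and $u(a)$ maps it into $Y'$. Subtract from $M_1$ the product given by Lemma \ref{lift} for $u$, $Y'$ and $\alpha$. Now $D$ vanishes on $\ker u_0$.

We may assume that the image of $u_0$ is a fixed group $\bigoplus_l\Z/d_l\Z$ with few summands, that fixed vectors $y_l$ map to its standard generators, and that all the functions $M_iy_l$ are admissible. Let $U(p)$ be an admissible integer lift of $u_0$. Let $W_i$ be an admissible lift of the matrix with columns $M_iy_l$. Since $y-\sum_l(Uy)_ly_l$ lies in $\ker u_0$, we have $D=W_1U+W_2U+W_3U$. Subtract these three products.
\end{proof}

\subsection{Proof of the structure theorem}

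We keep $J$ and $j$ as above. The next lemma repairs the damage that products do in the directions of $J$.

\begin{lemma}[One more direction]\label{more} Let $M$ be admissible with values in $\Hom(F,\T^N)$, and suppose that its alternating sum is small on a dense set of $j$-quadruples. Then there is an admissible function $R$ with small values such that $M-R$ is $j$-affine on a dense set.
\end{lemma}

\begin{proof} Fix $x^3_j=z$, and put $M_1=M_2=M$ and $M_3(c)=-M(-c-z)-M(z)$. We get a system in which $D$ is small. Let $q$ be moderate with $qM=0$. A random matrix $B\in(\Z/q\Z)^{m\times N}$ kills a given non-zero element of the image of $D$ with probability at most $2^{-m}$. So for some $m\leq L^{O(1)}$, one matrix $B$ is injective on the image of $D$ for half of the triangles. There the system is controlled by the maps $BM_i$. By Lemma \ref{vanish},
$$M_1+M_2+M_3=W_1U_1+W_2U_2+W_3U_3=:WU$$
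on a dense set of triangles, where $W_iU_i$ is a product depending on the $i$-th vertex. We regard this set as a subset of $F^{r+1}$ with coordinates $(p,a,b)$. After rescaling, $U$ and $q'W$ are integral for a moderate $q'$. Let $m'$ be the number of rows of $U$.

Let $i\in J$. Both $W$ and $U$ are $i$-affine, and so is $WU$ modulo $1$. Denoting their values on an $i$-quadruple by superscripts, we get
$$(W^2-W^1)(U^3-U^1)+(W^3-W^1)(U^2-U^1)=0\pmod1.$$
We may assume that the lattice $\Lambda=(U^3-U^1)F+q'\Z^{m'}$ is the same for a dense set of quadruples. For each vector $v$ in a basis of $\Lambda$, the identity gives a vector $v'\in(\Z/q'\Z)^{m'}$ with $W^2v=W^1v+(W^3-W^1)v'$ modulo $1$. We may assume that the vectors $v'$ are fixed too. Then the restriction of $W^2$ to $\Lambda$ is determined modulo $1$ by the first and third points. Also $U^4-U^2=U^3-U^1$, so $U^2$ modulo $\Lambda$ is determined by the fourth point.

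Fix the $i$-th coordinates of the first and third points, and in a second round that of the fourth. We get a dense set on which $W|_\Lambda$ modulo $1$ and $U$ modulo $\Lambda$ are constant along $i$-lines. On this set, any difference of $W$ along an $i$-line times any difference of $U$ along an $i$-line vanishes modulo $1$.

Do this for every $i\in J$, choose a base point for $J$, and expand as in (\ref{expand}). Then $W_IU_{I'}=0$ modulo $1$ whenever $I\cap I'\neq\emptyset$. Hence $M_1+M_2+M_3=R_1+R_2+R_3$ on a dense set of triangles, where
$$R_l=\sum_{I\cap I'=\emptyset}(W_l)_I(U_l)_{I'}\pmod1.$$
Each $R_l$ is a function of the $l$-th vertex and has small values. It is admissible, because in each term only one factor depends on a given variable of $J$. Corollary \ref{affine} now applies to $M-R_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}] By Lemmas \ref{removal} and \ref{cell} we may subtract a form and assume that $\phi(x,y)=c(x)+M(x)y$ is multi-affine on a set $\Omega$ that is dense over $X$.

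Let $X'\subseteq X$ be dense and let $j\in[r]$. For a dense set of $j$-quadruples in $X'$ the four fibres have a dense intersection. The alternating sum of $M$ is constant on this intersection, so its kernel has moderate index. Thus $M$ has the following property.
\begin{itemize}
\item[($*$)] In every dense subset of $X$ and in every direction, a dense set of quadruples have small alternating sum.
\end{itemize}
This property survives if we subtract from $M$ a multi-affine function or a function with small values.

In each direction in turn, pigeonhole the order of the image of the alternating sum and apply Corollary \ref{affine}. We find a moderate $q$ such that $qM$ is multi-affine on a dense set. By the induction hypothesis $qM$ agrees with a form $\Phi_1$ on a dense subset of one of its cells. There $M-\Phi_1/q$ is killed by $q$ and satisfies ($*$). Apply Lemma \ref{more} successively for $j=1,\dots,r$, with $J=[j-1]$. On a dense set, $M-\Phi_1/q$ becomes multi-affine after we subtract a function with small values. By the induction hypothesis again, there is a form $\Phi$ such that $M(x)-\Phi(x)$ is small for a dense set of $x\in X$.

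Pigeonhole the value of $(M(x)-\Phi(x))y$ in each fibre, pass to a cell, and discard unpopular $x$. We are left with a set, dense over its projection, on which $\phi(x,y)-\Phi(x)y$ is multi-affine and equal to a function $c'(x)$. Fixing $y$ shows that $c'$ is multi-affine on a dense subset of the projection. So $c'$ agrees with a form on a dense set, and $\phi$ agrees with a form over that set.

The number of successive steps depends only on $k$, so the bounds have the stated shape.
\end{proof}

\section{Quantitative higher order Fourier analysis}

\subsection{The inverse theorem}

We write $\Delta_hf(x)=f(x+h)\overline{f(x)}$ and $\|f\|_{U^k}^{2^k}=\E\,\Delta_{h_1}\cdots\Delta_{h_k}f(x)$. This makes sense for periodic functions on $F$, and it is unchanged by pulling back along a surjective homomorphism.

\begin{theorem}[Inverse theorem]\label{inverse} For every $k\geq1$ there is a constant $C$ with the following property. Let $A$ be a finite abelian group and let $\pi:\Z^n\to A$ be a surjective homomorphism. Let $f:A\to\C$ satisfy $|f|\leq1$ and $\|f\|_{U^{k+1}}\geq\delta>0$. Put $L=2+\log(|A/k!A|/\delta)$. Then there is a bracket phase $\chi$ of degree $k$ and size at most $L^C$ such that
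$$\bigl|\E_{x\in\Z^n}f(\pi x)\overline{\chi(x)}\bigr|\geq\exp(-L^C).$$
Moreover $\chi(x)=\Theta(g(x)\Gamma)$. Here $G/\Gamma$ is a connected filtered nilmanifold of degree $k$ and dimension at most $L^C$, with a Mal'cev basis whose structure constants are integers of absolute value at most $k$. The map $g:\Z^n\to G$ is polynomial, $g(x)\Gamma$ is periodic, $|\Theta|\leq1$, and $\Theta$ has Lipschitz constant at most $\exp(L^C)$.
\end{theorem}

The conventions for nilmanifolds are those of \cite{GT2}. The first step of the proof needs no assumption on $A$. A form is {\bf proper} if none of its brackets has support $[k]$.

\begin{theorem}[Regularization on arbitrary groups]\label{regular} For every $k\geq1$ there is a constant $C$ with the following property. Let $L\geq2$, and let $f:F\to\C$ be periodic with $|f|\leq1$ and $\|f\|_{U^{k+1}}\geq e^{-L}$. Then there are a proper scalar form $T$ of size at most $L^C$ and functions $b_1,\dots,b_k$ on $F^k$, where $|b_i|\leq1$ and $b_i$ does not depend on $x_i$, such that
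$$\Bigl|\E_x\,f(x_1+\dots+x_k)e(-T(x))\prod_{i=1}^kb_i(x)\Bigr|\geq\exp(-L^C).$$
\end{theorem}

\begin{proof} For $h\in F^{k-1}$ write $\Delta_h=\Delta_{h_1}\cdots\Delta_{h_{k-1}}$. The average of $\|\Delta_hf\|_{U^2}^4$ is large. So for a dense set of $h$ there is $\xi(h)\in\T^n$ such that $|\E_y\Delta_hf(y)e(-\xi(h)y)|$ is large.

We use Gowers's lemma (\cite[Proposition 6.1]{Gow}; see \cite[Section 5]{GT} for general groups). It says that if $|g|\leq1$ and $\E_a1_S(a)|\widehat{\Delta_ag}(\zeta(a))|^2\geq\epsilon$, then $\zeta$ respects a set of quadruples in $S$ of density at least $\epsilon^4$. Apply it on each popular $j$-line, where $g$ is the derivative of $f$ in the other directions, and then apply Corollary \ref{affine}. Doing this for each $j$ in turn makes $\xi$ multi-affine on a dense set. By Theorem \ref{structure} it agrees with a form $\Phi$ on a dense subset.

Put $T(h,y)=\Phi(h)y$, and let $b_k(h)$ be the phase that makes the average over $y$ non-negative. It remains to note that $\Delta_hf(y)$ is the product of $f(h_1+\dots+h_{k-1}+y)$ and factors that each miss some $h_i$.
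\end{proof}

\subsection{Substitution in forms}

A rational function on a subset of $F^k$ has {\bf arity} at most $s$ if it is a sum of functions that each depend on at most $s$ of the variables $x_1,\dots,x_k$. A {\bf cylinder intersection} is a set $B_1\cap\dots\cap B_k$ in which $B_i$ does not depend on $x_i$. A function is {\bf degenerate} if $F^k$ can be partitioned into moderately many cylinder intersections on each of which it has arity less than $k$.

A function $g$ on $F^k$ with $|g|\leq1$ is {\bf biased} if $|\E\,g\prod b_i|$ is large for some $b_i$ as in Theorem \ref{regular}. By pigeonholing, if $g$ is biased and $R$ is degenerate, then $g\,e(R)$ is biased. We also use the standard consequence of the Cauchy--Schwarz inequality
\begin{equation}\label{gcs}
\Bigl|\E_x\,f(x_1+\dots+x_k)\prod_{i=1}^kb_i(x)\Bigr|\leq\|f\|_{U^k}.
\end{equation}

Let $T$ be a proper scalar form with brackets $t_j=\{P_j\}$. For $\sigma\in S_k$ put $T^\sigma(x)=T(x_{\sigma(1)},\dots,x_{\sigma(k)})$. We write $T(x;t)$ and $P_j(x;t)$ for the underlying polynomials.

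\begin{lemma}[Substitution]\label{subst} Let $\ell_i(x)=z_i+\sum_{l}a_{il}x_l$ for $i\in[k]$, where $z_i\in F$ and the $a_{il}$ are integers of size $O_k(1)$. Let $S\subseteq F^k$. Let $t_j':S\to\Q$ be functions, each with values in an interval of length $1/5$, such that $t'_j=P_j(\ell(x);t')$ modulo $1$. Then $F^k$ can be partitioned into moderately many cylinder intersections $B$ such that
$$T(\ell(x);t')-\sum_{\sigma\in S_k}a_{1\sigma(1)}\cdots a_{k\sigma(k)}T^\sigma(x)$$
has arity less than $k$ on each $B\cap S$.
\end{lemma}

\begin{proof} For a function $P$ of $(x_i)_{i\in I}$ put
$$P^*(x)=\sum_{\sigma}\Bigl(\prod_{i\in I}a_{i\sigma(i)}\Bigr)P\bigl((x_{\sigma(i)})_{i\in I}\bigr),$$
where $\sigma$ runs over the injections $I\to[k]$. By induction on $j$ we construct a partition such that $t_j'-t_j^*$ has arity less than $|I_j|$ on each $B\cap S$. The analogous statement for the coordinates of $x_i$ holds because $\ell_i(x)-x_i^*=z_i$.

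Suppose the statement is known for the brackets that occur in an $I$-polynomial $P$. Multiply out each monomial of $P(\ell(x);t')$. A term has arity less than $|I|$ unless the monomial has full support, every factor contributes its starred part, and the injections of the factors have disjoint images. It follows that on $B\cap S$
\begin{equation}\label{star}
P(\ell(x);t')=P^*(x)+\sum_{|K|<|I|}R_K(x_K)
\end{equation}
for some functions $R_K$.

For $P=P_j$ this gives $t_j'=t_j^*+\sum_K\{R_K\}$ modulo $1$. As $T$ is proper, the right side is a sum of $O_k(1)$ bounded functions that each miss a variable. So we can cut $B$ into $O_k(1)$ cylinder intersections on which it varies by at most $1/2$. On each of them the two sides differ by a constant integer, and this completes the induction. The lemma is (\ref{star}) for $P=T$.
\end{proof}

\begin{corollary}\label{dilate} For $z\in F^k$ and an integer $q=O_k(1)$, the function $T(z+qx)-q^kT(x)$ is degenerate.
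\end{corollary}

\begin{proof} Confining each $t_j(z+qx)$ to an interval of length $1/5$ partitions $F^k$ into moderately many cylinder intersections. Apply Lemma \ref{subst} with each of them as $S$.
\end{proof}

\begin{lemma}\label{trans} If $T$ is a proper form and both $g$ and $e(T)$ are biased, then $g\,e(T)$ and $g\,e(-T)$ are biased.
\end{lemma}

\begin{proof} Let $g_1=g\prod b_i$ and $g_2=e(T)\prod b_i'$ have large means. Then $\E_z\E_xg_1(x)g_2(z+x)$ is large in absolute value. So $g(x)e(T(z+x))$ is biased for some $z$, and Corollary \ref{dilate} removes $z$. By conjugation $e(-T)$ is biased too.
\end{proof}

\subsection{Symmetry and integration}

\begin{lemma}[Symmetry]\label{sym} Let $|f|\leq1$ and let $T$ be a proper form such that $f(x_1+\dots+x_k)e(-T(x))$ is biased. Then $e(T^\sigma-T)$ is biased for every $\sigma\in S_k$.
\end{lemma}

\begin{proof} By Lemma \ref{trans} it is enough to treat a transposition, say $\sigma=(12)$. Let $g=e(-T)\prod b_i$ witness the hypothesis, and write $x'=(x_3,\dots,x_k)$. By the Cauchy--Schwarz inequality,
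$$\E_{x',v}\bigl|\E_{x_1}g(x_1,v-x_1,x')\bigr|^2=\E_{s,x}\,g(x_1,x_2+s,x')\overline{g(x_2,x_1+s,x')}$$
is large. Fix a suitable $s$. Every factor coming from a $b_i$ misses a variable, so $e(T(x_2,x_1+s,x')-T(x_1,x_2+s,x'))$ is biased. Corollary \ref{dilate} removes $s$.
\end{proof}

\begin{lemma}[Integration]\label{integrate} Let $f:F\to\C$ satisfy $|f|\leq1$, and let $\|f\|_{U^{k+1}}$ be large. Then there are $z_0\in F$ and a bracket phase $\chi$ of degree $k$ with few brackets such that $f(z_0+k!\,s)\overline{\chi(s)}$, as a function of $s$, has large $U^k$ norm.
\end{lemma}

\begin{proof} Put $q=k!$ and $s=x_1+\dots+x_k$, and take $T$ from Theorem \ref{regular}. Replace $x$ by $z+qx$ and average over $z\in F^k$. By Corollary \ref{dilate}, the function $f(z_0+qs)e(-q^kT(x))$ is biased for some $z_0$. Multiply it $q^{k-1}$ times by each $e(T-T^\sigma)$. By Lemmas \ref{sym} and \ref{trans}, the function
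$$g(x)=f(z_0+qs)\,e\Bigl(-q^{k-1}\sum_{\sigma\in S_k}T^\sigma(x)\Bigr)$$
is biased.

Let $\Lambda_s$ be the set of $t\in\Q^m$ with $t_j=P_j(s,\dots,s;t)$ modulo $1$ for all $j$. For $c\in\{0,\frac1{10},\dots,\frac9{10}\}^m$ put
$$\omega_c(s)=\sum_{t\in\Lambda_s}\prod_j\omega(t_j-c_j).$$
The translates of $\omega$ by $\frac1{10}\Z$ add up to $1$. Summing over the coordinates from last to first gives $\sum_c\omega_c=1$. So $g(x)\omega_c(s)$ is biased for some $c$.

Where $\omega_c(s)\neq0$, exactly one $t'=t'(s)\in\Lambda_s$ contributes to it. Apply Lemma \ref{subst} on this set, with every $\ell_i(x)$ equal to $s$. It shows that we may replace $\sum_\sigma T^\sigma(x)$ by $T(s,\dots,s;t')$. Thus $f(z_0+qs)\overline{\chi(s)}$ is a biased function of $x$, where
$$\chi(s)=\omega_c(s)\,e\bigl(q^{k-1}T(s,\dots,s;t'(s))\bigr).$$
This has the shape (\ref{phase}), with brackets $t_j'-c_j$ of weights $|I_j|<k$. Now use (\ref{gcs}).
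\end{proof}

\subsection{Bracket phases are nilsequences}

\begin{lemma}\label{nil} A bracket phase of degree $k$ and size $m\leq L$ has a representation $\Theta(g(x)\Gamma)$ as in Theorem \ref{inverse}, with dimension at most $(m+1)^k$ and moderate Lipschitz constant.
\end{lemma}

\begin{proof} Add a variable $t_{m+1}$ of weight $k$ and put $P_{m+1}=P$. For $i\geq0$ let $G_i$ consist of the maps of $\R^{m+1}$ of the shape
$$t_j\mapsto t_j+Q_j(t_1,\dots,t_{j-1}),$$
where $Q_j$ is a real polynomial of weighted degree at most $w_j-i$. An element $h\in G_0$ lies in $G_i$ exactly when $Q\mapsto Q\circ h-Q$ lowers weighted degrees by at least $i$. Hence the $G_i$ are groups with $[G_i,G_{i'}]\leq G_{i+i'}$, and $G_{k+1}$ is trivial.

Let $G=G_1$, and let $\Gamma\leq G$ consist of the maps with integer coefficients. The vector fields $t^\alpha\partial_j$ with $\deg t^\alpha<w_j$, ordered by $w_j-\deg t^\alpha$, form a Mal'cev basis of $G/\Gamma$. There are at most $(m+1)^k$ of them, and their structure constants are integers of absolute value at most $k$.

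Define $h_x\in G_0$ by $t_j\mapsto t_j-P_j(x,t)$. Then
$$\chi(x)=\sum_{v\in\Z^{m+1}}\psi(h_x^{-1}v),\qquad\psi(t)=e(t_{m+1})\max(0,1-|t_{m+1}|)\prod_{j\leq m}\omega(t_j).$$
Reducing the coefficients of one coordinate after another, write $h_0^{-1}=\varepsilon\gamma$ in $G_0$, where $\gamma$ has integer coefficients and $\varepsilon$ has all coefficients of its $Q_j$ in $[0,1)$. Put
$$g(x)=\varepsilon^{-1}h_x^{-1}\gamma^{-1},\qquad\Theta(h\Gamma)=\sum_{v\in\Z^{m+1}}\psi(\varepsilon hv).$$
The $j$-th coordinate of $g(x)t-t$ is a rational polynomial in $(x,t)$ of weighted degree at most $w_j$ that vanishes at $x=0$. So $g(x)\in G$, and $\chi(x)=\Theta(g(x)\Gamma)$.

Form the same groups in the variables $(x,t)$. The map $(x,t)\mapsto(x,g(x)t)$ has level $0$, and translations in $x$ have level $1$. Derivatives of $g$ correspond to commutators with translations. So the $i$-th derivatives of $g$ take values in $G_i$, which means that $g$ is polynomial. The coefficients of $g(x)^{-1}g(x+a)t-t$ are rational polynomials in $(x,a)$ that vanish at $a=0$. Hence $g(x)\Gamma$ is periodic.

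The map $\varepsilon$ acts on polynomials of weighted degree at most $k$ by a unitriangular matrix with few rows and entries of moderate size. So the coefficients of $\varepsilon^{-1}$ have moderate size. Therefore $\psi\circ\varepsilon$ is supported in a box of moderate size and has moderate Lipschitz constant. By triangularity, $|\Theta|\leq1$ and each $h\Z^{m+1}$ has moderately many points in such a box. An element of $G$ with Mal'cev coordinates at most $\eta\leq1$, and its inverse, move these points by at most a moderate multiple of $\eta$. This gives the Lipschitz bound.
\end{proof}

The next lemma shows that bracket phases are obstructions to uniformity.

\begin{lemma}[Converse]\label{converse} Let $\chi$ be a bracket phase of degree $k$ and size $m\leq L$. If $|f|\leq1$ and $|\E f\overline\chi|\geq e^{-L}$, then $\|f\|_{U^{k+1}}\geq\exp(-O_k(L^2))$.
\end{lemma}

\begin{proof} Put $s=x_1+\dots+x_{k+1}$ and $\eta=e^{-L}/(100L)$. We partition $F^{k+1}$ into cylinder intersections. On each of them, either $\chi(s)$ vanishes, or every $t_j(s)$ has arity at most $w_j$ and varies by at most $\eta$.

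Suppose this has been arranged for the brackets before $t_j$. Then $P_j$ is a sum of $O_k(1)$ functions $R_K$ of at most $w_j$ variables. Cut the current piece into $\eta^{-O_k(1)}$ cylinder intersections on which $\sum\{R_K\}$ varies by at most $\eta$. On each of them, either $\omega(t_j)$ vanishes identically or $t_j-\sum\{R_K\}$ is constant.

In the end there are $\exp(O_k(L^2))$ pieces. On each, $\chi(s)$ is within $10m\eta$ of a constant times the phase of a function of arity at most $k$. Apply (\ref{gcs}) in $k+1$ variables.
\end{proof}

\subsection{Proof of the inverse theorem}

Bracket phases of degree at most $k$ are closed under products, and their sizes add. They are also closed under rational affine changes of the variable.

Write $A=\bigoplus_{i\leq n'}\Z/N_i\Z$, and let $\pi_0:\Z^{n'}\to A$ be the standard map. Apply Lemma \ref{integrate} to $f\circ\pi_0$. Apply it again, with $k-1$, to the resulting function, and continue down to the $U^1$ norm. With $q=1!\,2!\cdots k!$ we get an element $a\in A$ and a bracket phase $\chi_0$ of degree $k$ with few brackets such that
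$$\bigl|\E_xf(a+q\pi_0x)\overline{\chi_0(x)}\bigr|$$
is large.

Let $d_i=\gcd(q,N_i)$, and choose a unit $g_i$ modulo $N_i$ with $q=d_ig_i$ modulo $N_i$. The map $\pi'(x)=(g_ix_i)_i$ is onto $A$, and $q\pi_0x=\pi'(Dx)$ for the diagonal matrix $D$ with entries $d_i$. The index of $D\Z^{n'}$ is $|A/qA|\leq|A/k!A|^k$, which is moderate. So $f(a+\pi'x)$ has large correlation with $1_{D\Z^{n'}}(x)\chi_0(D^{-1}x)$. The indicator function is an average of rational linear phases, so we may replace it by one of them. After a translation that absorbs $a$, we have a bracket phase $\chi_1$ with large correlation with $f\circ\pi'$.

Finally choose a homomorphism $\sigma:\Z^n\to\Z^{n'}$ with $\pi'\sigma=\pi$. The map $(x,\lambda)\mapsto\sigma x+\lambda$ sends $\Z^n\times\ker\pi'$ onto $\Z^{n'}$. So for some $\lambda\in\ker\pi'$, the bracket phase $\chi(x)=\chi_1(\sigma x+\lambda)$ has large correlation with $f\circ\pi$. Lemma \ref{nil} gives its representation as a nilsequence, and Theorem \ref{inverse} is proved.

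\end{document}
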